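# The Pătraşcu–Roditty Set Disjointness Conjecture Is False

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pătraşcu and Roditty conjectured that answering disjointness queries on $n$ subsets of a polylogarithmic universe in constant time requires $\tilde\Omega(n^2)$ space. We refute this conjecture. For every $\varepsilon>0$ we give a deterministic data structure of size $n^2/2^{(\log\log n)^{2-\varepsilon}}$ that returns the size of any pairwise intersection in constant worst-case time. The same bound, in terms of the total size of the sets, holds over arbitrary universes. This refutes the other standard form of the conjecture. With polylogarithmic query time, the saving over a polylogarithmic universe grows to $n^{\Omega(1/(\log\log n)^2)}$.

## 1. Introduction

In the set disjointness problem we preprocess sets $S_1,\dots,S_n\subseteq[D]$ of total size $N$. A query $(i,j)$ asks whether $S_i\cap S_j=\emptyset$. We use the word RAM with logarithmic word size, and we measure space in words.

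A table of all answers gives constant query time. Two standard conjectures say that this is essentially optimal. We follow the formulations in [GKLP17], where $\tilde\Omega$ hides polylogarithmic factors.

**Conjecture A** (Pătraşcu–Roditty [PR10]). If $D=\log^c n$ for a large enough constant $c$, then constant query time requires space $\tilde\Omega(n^2)$.

**Conjecture B** (implicit in Cohen–Porat [CP10]). Over an arbitrary universe, constant query time requires space $\tilde\Omega(N^2)$.

These conjectures underlie conditional lower bounds for distance oracles and other data structures [PR10, PRT12, GKLP17].

### Previous results

The classical upper bound is space $O(N^2/T^2+N)$ with query time $O(T)$ [CP10, GKLP17].

Alman and Vassilevska Williams [AW26] recently obtained space $O(n^2/D^{0.063})$ with query time $O(D^{0.437})$ for $D\le n^{1/18}$. More generally, for every $q>0$ they obtain query time $O(D^q)$ with space $O(n^2/D^{\gamma})$ for some $\gamma=\gamma(q)>0$. See [KL26, Thin26] for simplifications and better exponents. In these bounds the saving is a fixed power of the query time. At constant or polylogarithmic query time, it therefore disappears into the $\tilde\Omega$.

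In the other direction, Garg, He, Li, Papakonstantinou and Yang [GHLPY26] proved the analogue of Conjecture A for $D=n$, even for systematic data structures. They presented this as evidence for Conjecture A, which they left open.

### New results

Both conjectures are false. All our data structures are deterministic, have worst-case query time, and can be built in polynomial time.

**Theorem 1.** Fix $\kappa\ge1$ and $0<\varepsilon<1$. Any $n$ subsets of a universe of size $D\le 2^{(\log\log n)^\kappa}$ can be stored in space
$$O\!\left(n^2\big/2^{(\log\log n)^{2-\varepsilon}}\right)$$
so that $|S_i\cap S_j|$ can be computed in $O(1)$ time.

The saving exceeds every fixed power of $\log n$, so it does not matter whether space is counted in bits or in words. The query time also need not depend on the exponent $c$ in Conjecture A. For every $c$ and all large $n$, our proof gives space $O(n^2/2^{(\log\log n)^{1.3}})$ with **56 non-adaptive cell probes**.

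**Theorem 2.** Fix $0<\varepsilon<1$. Any family of at most $N$ sets of total size at most $N$ can be stored in space $O(N^2/2^{(\log\log N)^{2-\varepsilon}})$ so that $|S_i\cap S_j|$ can be computed in $O(1)$ time.

The conjectures are also invoked for polylogarithmic query time. There we save much more.

**Theorem 3.** Intersection sizes can be computed:

1. in time $O(\log^2 n)$ and space $n^{2-\Omega(1/(\log\log n)^2)}$, if $D=\log^c n$ for a fixed $c$;
2. in time $O(\log^{3/2}N)$ and space $N^2/2^{\Omega(\sqrt{\log N/\log\log N})}$, over an arbitrary universe.

All these savings are subpolynomial. We do not refute the weaker hypothesis in which $\tilde\Omega(n^2)$ is replaced by $n^{2-o(1)}$.

### Overview

An identity of Schönhage [Sch81] writes an inner product of dimension $D$ as a sum of nine values, minus an inner product of dimension $D/4$. The idea of using this identity to share values among entries of a thin matrix product comes from [AW26].

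The identity tolerates certain arbitrary interference terms. We use these terms to superpose the data of $K$ different queries, indexed by a *class* $k$. Each of the nine values is then shared by $K$ queries, so tabulating these values saves a factor of about $K$. Repeating this for $\log_4D$ rounds would give query time $O(\log D)$.

For constant time, we want to add together the tables of different rounds. This requires those rounds to read the same address, and the address must remain consistent with every class $k$. The obstacle is that the remainder of a round depends on the address bits that concealed $k$ in that round. A later round needs those bits, and putting them in the same address would reveal $k$.

We let each round *erase* this dependence. It writes the old bits into slot $k$ of a fresh array, and its remainder depends only on the other slots.

Nested arrays with $K$ slots are far too long to fit in an address. We compress them using the Frankl–Wilson construction [FW81], in the spirit of matching-vector protocols for private information retrieval [DG16, LVW17]. We limit the nesting depth with a merging schedule in the style of Bentley and Saxe [BS80].

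## 2. Three ingredients

Throughout, $\mathbb F=\mathbb F_p$ for a prime $p$, and $\langle\cdot,\cdot\rangle$ is the standard bilinear form. Logarithms are in base 2 unless stated otherwise.

### 2.1 Schönhage's identity

Split $a,b\in\mathbb F^{4d}$ into blocks $a_{ij},b_{ij}\in\mathbb F^d$ with $i,j\in\{1,2\}$. Define linear maps $L_{ij},M_{ij}:\mathbb F^{4d}\to\mathbb F^d$, for $i,j\in\mathbb F_3=\{0,1,2\}$, by

$$
(L_{ij}a)=\begin{pmatrix}0&-a_{11}-a_{21}&-a_{12}-a_{22}\\0&a_{11}&a_{12}\\0&a_{21}&a_{22}\end{pmatrix},\qquad
(M_{ij}b)=\begin{pmatrix}0&0&0\\-b_{11}-b_{12}&b_{11}&b_{12}\\-b_{21}-b_{22}&b_{21}&b_{22}\end{pmatrix}.
$$

**Lemma 4** ([Sch81]). For all $\alpha_0,\alpha_1,\alpha_2,\beta_0,\beta_1,\beta_2\in\mathbb F^d$,
$$
\sum_{i,j\in\mathbb F_3}\langle L_{ij}a+\alpha_i,\;M_{ij}b+\beta_j\rangle=\langle a,b\rangle+\Big\langle\sum_i\alpha_i,\;\sum_j\beta_j\Big\rangle .
$$

*Proof.* We have $\sum_{i,j}\langle L_{ij}a,M_{ij}b\rangle=\langle a,b\rangle$. The cross terms vanish, because $\sum_iL_{ij}a=0$ for each $j$ and $\sum_jM_{ij}b=0$ for each $i$. ∎

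### 2.2 Compressed arrays

Let $Q\ge3$ be a power of 3, and suppose $p>Q$. Put
$$\mathcal K=\{0,1\}^{Q^2-1},\qquad K=|\mathcal K|,\qquad r=Q^{2Q}.$$

**Lemma 5** (after [FW81]). There are $\mathcal K\times\mathcal K$ matrices $E$ over $\mathbb F_3$ and $P$ over $\mathbb F$ such that:

- both have rank at most $r$, and all their diagonal entries equal 1;
- for all $k\ne k'$, at least one of $E(k,k')$ and $P(k,k')$ is zero.

*Proof.* Let $\delta<Q^2$ be the Hamming distance between $k$ and $k'$. Set
$$E(k,k')=\binom{\delta+Q-1}{Q-1}\bmod 3,\qquad P(k,k')=\prod_{i=1}^{Q-1}\Big(1-\frac{\delta}{iQ}\Big)\in\mathbb F .$$
Both equal 1 when $\delta=0$. By Lucas's theorem, $E(k,k')\ne0$ only if $Q$ divides $\delta$. If also $\delta>0$, then $P(k,k')=0$.

For the rank, fix $k$. The indicator of $k_t\ne k'_t$ is either $k'_t$ or $1-k'_t$. The number $\binom\delta i$ is the $i$-th elementary symmetric polynomial of these indicators. Also
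$$\binom{\delta+Q-1}{Q-1}=\sum_{i<Q}\binom{Q-1}{i}\binom{\delta}{i}.$$
So every row of $E$ or $P$ is a polynomial of degree less than $Q$ in the bits of $k'$, over the respective field. These functions span a space of dimension at most $\sum_{i<Q}\binom{Q^2-1}{i}\le r$. ∎

Fix factorizations
$$E(k,k')=\langle u_k,v_{k'}\rangle,\qquad P(k,k')=\langle \pi_k,\rho_{k'}\rangle,$$
with $u_k,v_k\in\mathbb F_3^r$ and $\pi_k,\rho_k\in\mathbb F^r$.

Let $W$ be a vector space over $\mathbb F_3$. We treat $z=(z_1,\dots,z_r)\in W^r$ as an array with $K$ slots. *Reading* slot $k$ and *writing* $w\in W$ to slot $k$ are defined by
$$z[k]=\sum_{t=1}^r v_{k,t}\,z_t,\qquad z^{k\leftarrow w}=\big(z_t+u_{k,t}\,(w-z[k])\big)_{t=1}^r .$$
Then $z^{k\leftarrow w}[k']=z[k']+E(k,k')(w-z[k])$. Lemma 5 gives
$$z^{k\leftarrow w}[k]=w,\qquad (z^{k\leftarrow w})^{k\leftarrow z[k]}=z,\tag{1}$$
$$z^{k\leftarrow w}[k']=z[k']\quad\text{if }k'\ne k\text{ and }P(k,k')\ne0.\tag{2}$$
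Thus a write to slot $k$ may damage other slots, but only those to which row $k$ of $P$ gives weight zero.

### 2.3 A schedule

The construction has rounds $l=1,\dots,m$. Round $l$ creates register $l$. Of the registers that are currently live, it absorbs a set $C_l$ and keeps the rest, $U_l$. We write $\Lambda_l$ for the set of live registers after round $l$.

**Lemma 6.** Let $g\ge2$ and $h\ge1$ be integers, and let $m=g^h-1$. There are sets with
$$\Lambda_0=\emptyset,\qquad \Lambda_{l-1}=U_l\sqcup C_l,\qquad \Lambda_l=U_l\sqcup\{l\}\qquad(l\in[m]),$$
and a partition of $[m]$ into at most $2h$ *colors*, with the following properties.

**(a)** For each color $\gamma$, the sets $\{l\}\cup C_l$ with $l\in\gamma$ are pairwise disjoint. They are also disjoint from $U_{l'}$ for every $l'\in\gamma$.

**(b)** Every chain $l_1,l_2,\dots$ with $l_j\in C_{l_{j+1}}$ has at most $gh$ terms.

*Proof.* For $l\in[m]$, let $\nu(l)\in\{0,\dots,h-1\}$ be the number of trailing zeros of $l$ in base $g$. Call $g^j\lfloor l/g^j\rfloor$ the $j$-th truncation of $l$, for $j\ge0$. Let $\Lambda_l$ be the set of nonzero truncations of $l$.

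Fix $l$ and put $i=\nu(l)$. For $j>i$, the $j$-th truncations of $l$ and $l-1$ coincide. Let $U_l$ be the set of their nonzero values. Every element of $U_l$ has $\nu>i$.

For $j\le i$, the $j$-th truncation of $l$ is $l$, and that of $l-1$ is $l-g^j$. Hence $\Lambda_l=U_l\sqcup\{l\}$. Put $C_l=\Lambda_{l-1}\setminus U_l$.

Each $t\in C_l$ equals $l-g^j$ for some $j\le i$, and we claim that $\nu(t)=j$. This is clear for $j<i$. For $j=i$, if $g^{i+1}$ divided $t$, then $t$ would be the $(i+1)$-st truncation of $l$, and so would lie in $U_l$. Therefore
$$t\in C_l\quad\Longrightarrow\quad l=t+g^{\nu(t)}\ \text{ and }\ \nu(t)\le\nu(l).\tag{3}$$

Color $l$ by the pair consisting of $\nu(l)$ and the parity of $l/g^{\nu(l)}$. By (3), the sets $C_l$ are pairwise disjoint, and no element of $C_l$ has the same color as $l$. Within a color with $\nu=i$, the elements of $\{l\}\cup C_l$ have $\nu\le i$, while those of $U_{l'}$ have $\nu>i$. This proves (a).

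Along a chain, $\nu$ never decreases. While it stays equal to $i$, the quotient $l/g^i$ increases by one at each step and is never divisible by $g$. So each of the $h$ values of $\nu$ occurs fewer than $g$ times. This proves (b). ∎

## 3. The main identity

We keep the notation of Section 2.

**Proposition 7.** There are a set $\Omega$ with $\log_3|\Omega|\le m^2r^{gh}$, and maps $V_{\gamma,k,e}:\Omega\to\Omega$ indexed by colors $\gamma$, classes $k\in\mathcal K$ and elements $e\in\mathbb F_3$, with the following property.

For all functions $a,b:\mathcal K\times\Omega\to\mathbb F^{4^m}$ there are functions
$$T_{\gamma,e,e'}:\Omega^2\to\mathbb F^{r\times r},\qquad A,B:\mathcal K\times\Omega^2\to\mathbb F,$$
where $A$ is determined by $a$ alone and $B$ by $b$ alone, such that for all $k,x,y$,
$$
\langle a(k,x),b(k,y)\rangle=A(k,x,y)\,B(k,x,y)+\sum_{\gamma}\sum_{e,e'\in\mathbb F_3}\pi_k^{\top}\,T_{\gamma,e,e'}\big(V_{\gamma,k,e}\,x,\;V_{\gamma,k,e'}\,y\big)\,\pi_k .\tag{4}
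$$

The tables $T$ are not indexed by $k$, which is the source of the saving. The sum has at most $18h$ terms, however large $g$ is.

*Proof.*

**Step 1: registers.** Define $\mathbb F_3$-vector spaces recursively by
$$R_l=(\mathbb F_3\times R_{C_l})^r,$$
where $R_S=\prod_{t\in S}R_t$ for a set $S$, and $R_\emptyset=\{0\}$. So register $l$ is a compressed array. Each slot holds a *flag* in $\mathbb F_3$ together with a value for each register that round $l$ absorbs.

Let $\Omega=R_{[m]}$. For $x\in\Omega$, write $x_l$ and $x_S$ for its components.

We have $\dim R_l=r\,(1+\sum_{t\in C_l}\dim R_t)$. Unrolling this, every chain with $j$ terms that ends at $l$ contributes $r^j$. By (3), such a chain is determined by its first term. Lemma 6(b) now gives $\dim R_l\le mr^{gh}$, and hence $\dim\Omega\le m^2r^{gh}$.

**Step 2: addresses.** For a round $l$, a class $k$ and $e\in\mathbb F_3$, define the following *move* on $x\in\Omega$. Write $x_l[k]=(f,w)$, and make the simultaneous replacements
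$$x_l\ \mapsto\ x_l^{\,k\leftarrow(f+e,\;x_{C_l})},\qquad x_{C_l}\ \mapsto\ w .$$
The move adds $e$ to the flag in slot $k$, and swaps the rest of that slot with the registers in $C_l$. By (1), it is undone by the move with $-e$ in place of $e$.

Let $V_{\gamma,k,e}$ perform this move for every $l\in\gamma$. By Lemma 6(a), these moves act on disjoint sets of registers. Hence
$$V_{\gamma,k,e}^{-1}=V_{\gamma,k,-e}.$$

Now let $l\in\gamma$ and $X=V_{\gamma,k,e}\,x$, and let $f$ be the flag of $x_l[k]$. Lemma 6(a), (1) and (2) give
$$X_{U_l}=x_{U_l},\tag{5}$$
$$X_l[k]=(f+e,\;x_{C_l}),\tag{6}$$
$$X_l[k']=x_l[k']\quad\text{if }k'\ne k\text{ and }P(k,k')\ne0.\tag{7}$$

**Step 3: remainders.** We define functions
$$A_l,B_l:\mathcal K\times\Omega\times R_{\Lambda_l}\to\mathbb F^{4^{m-l}}$$
by induction on $l$. Since $\Lambda_0=\emptyset$, we may start with $A_0=a$ and $B_0=b$.

Let $l\ge1$ have color $\gamma$. Let $k'\in\mathcal K$, $e\in\mathbb F_3$, $X,Y\in\Omega$ and $\sigma\in R_{\Lambda_l}$. Define
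$$F_{l,e}(k',X,\sigma)=L_{ij}\,A_{l-1}\big(k',\;V_{\gamma,k',-e}X,\;(\sigma_{U_l},w)\big),$$
where $i$ is the flag of $X_l[k']$ and $(j,w)=\sigma_l[k']$. Symmetrically, define
$$G_{l,e}(k',Y,\sigma)=M_{ij}\,B_{l-1}\big(k',\;V_{\gamma,k',-e}Y,\;(\sigma_{U_l},w)\big),$$
where now $j$ is the flag of $Y_l[k']$ and $(i,w)=\sigma_l[k']$.

In both cases $(\sigma_{U_l},w)$ lies in $R_{U_l}\times R_{C_l}=R_{\Lambda_{l-1}}$, as required. Both functions depend on $\sigma$ only through $\sigma_{U_l}$ and $\sigma_l[k']$.

Next set
$$\alpha_{l,e}(k,x,\sigma)=\sum_{k'\ne k}P(k,k')\,F_{l,e}(k',V_{\gamma,k,e}\,x,\sigma),\qquad A_l=-\sum_{e\in\mathbb F_3}\alpha_{l,e},$$
$$\beta_{l,e}(k,y,\sigma)=\sum_{k'\ne k}P(k,k')\,G_{l,e}(k',V_{\gamma,k,e}\,y,\sigma),\qquad B_l=\sum_{e\in\mathbb F_3}\beta_{l,e}.$$
By induction, $A_l$ is determined by $a$ alone and $B_l$ by $b$ alone. Put
$$A(k,x,y)=A_m(k,x,y_{\Lambda_m}),\qquad B(k,x,y)=B_m(k,y,x_{\Lambda_m}).$$

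**Step 4: tables.** For $X,Y\in\Omega$, define
$$T_{\gamma,e,e'}(X,Y)=\sum_{l\in\gamma}\ \sum_{k',k''\in\mathcal K}\big\langle F_{l,e}(k',X,Y_{\Lambda_l}),\;G_{l,e'}(k'',Y,X_{\Lambda_l})\big\rangle\ \rho_{k'}\rho_{k''}^{\top}.$$
This definition singles out no class. For every $k$, the factorization of $P$ gives
$$\pi_k^\top T_{\gamma,e,e'}(X,Y)\,\pi_k=\sum_{l\in\gamma}\Big\langle\sum_{k'}P(k,k')F_{l,e}(k',X,Y_{\Lambda_l}),\ \sum_{k''}P(k,k'')G_{l,e'}(k'',Y,X_{\Lambda_l})\Big\rangle.\tag{8}$$

**Step 5: verification.** Fix $k,x,y$, and abbreviate
$$\mathbf a_l=A_l(k,x,y_{\Lambda_l}),\qquad \mathbf b_l=B_l(k,y,x_{\Lambda_l}).$$
Fix a round $l$ of color $\gamma$. Let $f$ and $f'$ be the flags of $x_l[k]$ and $y_l[k]$. We evaluate the $l$-th term of (8) at $X=V_{\gamma,k,e}\,x$ and $Y=V_{\gamma,k,e'}\,y$.

Consider the summands in its first factor.

- Let $k'=k$. Then $P(k,k)=1$ and $V_{\gamma,k,-e}X=x$. By (6), the flag of $X_l[k]$ is $f+e$, and $Y_l[k]=(f'+e',y_{C_l})$. By (5), $Y_{U_l}=y_{U_l}$. So this summand is $L_{f+e,\,f'+e'}\,\mathbf a_{l-1}$.

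- Let $k'\ne k$ with $P(k,k')\ne0$. By (5) and (7), $Y_{U_l}=y_{U_l}$ and $Y_l[k']=y_l[k']$. Hence $F_{l,e}(k',X,Y_{\Lambda_l})=F_{l,e}(k',X,y_{\Lambda_l})$. These summands therefore add up to $\alpha_{l,e}(k,x,y_{\Lambda_l})$, which does not depend on $e'$.

The second factor is evaluated in the same way. So the $l$-th term of (8) equals
$$\big\langle L_{f+e,\,f'+e'}\,\mathbf a_{l-1}+\alpha_{l,e}(k,x,y_{\Lambda_l}),\ \ M_{f+e,\,f'+e'}\,\mathbf b_{l-1}+\beta_{l,e'}(k,y,x_{\Lambda_l})\big\rangle .$$

As $(e,e')$ ranges over $\mathbb F_3^2$, so does $(i,j)=(f+e,f'+e')$. The $\alpha$ term depends only on $i$, and the $\beta$ term only on $j$. By Lemma 4, the sum over $(e,e')$ is
$$\langle\mathbf a_{l-1},\mathbf b_{l-1}\rangle-\langle\mathbf a_l,\mathbf b_l\rangle .$$

Finally, sum over all colors $\gamma$ and all $l\in\gamma$. The sum telescopes to
$$\langle\mathbf a_0,\mathbf b_0\rangle-\langle\mathbf a_m,\mathbf b_m\rangle=\langle a(k,x),b(k,y)\rangle-A(k,x,y)B(k,x,y),$$
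which is (4). ∎

## 4. Proof of Theorem 1

**Parameters.** Let $\lambda=\log\log n$, and assume $n$ is large. Fix an integer $h>2\kappa/\varepsilon$. Choose:

- $g=\lceil\lambda^{\kappa/h}\rceil+1$ and $m=g^h-1$;
- a power $Q$ of 3 with $\lambda^{1-\varepsilon/2}\le Q<3\lambda^{1-\varepsilon/2}$;
- a prime $p$ with $\max(D,Q)<p\le2\max(D,Q)$.

Then $\lambda^\kappa\le m=O(\lambda^\kappa)$, so $4^m\ge D$. Also
$$\tfrac12\,2^{\lambda^{2-\varepsilon}}\le K=n^{o(1)}.$$
Since $\kappa/h<\varepsilon/2$,
$$\log(m^2r^{gh})=O(\log\lambda+gQ\log Q)=O\big(\lambda^{1-\varepsilon/2+\kappa/h}\log\lambda\big)=o(\lambda).$$
Thus $\log|\Omega|=(\log n)^{o(1)}$, and $n_0:=K|\Omega|=n^{o(1)}$.

A matrix in $\mathbb F^{r\times r}$ takes $r^2\lceil\log p\rceil=(\log n)^{o(1)}$ bits, so it fits in one word.

**Storage.** Add empty sets until $n_0$ divides the number of sets. This changes that number by a factor $1+o(1)$. Index the sets by triples
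$$(I,k,x)\in[n/n_0]\times\mathcal K\times\Omega .$$
Let $\mathbf 1_{I,k,x}\in\mathbb F^{4^m}$ be the indicator vector of the corresponding set, padded with zeros. Since $p>D$, the inner product of two such vectors determines the size of the intersection.

For all $I,J\in[n/n_0]$ and $\Delta\in\mathcal K$, apply Proposition 7 to
$$a(k,x)=\mathbf 1_{I,k,x},\qquad b(k,y)=\mathbf 1_{J,\,k\oplus\Delta,\,y},$$
where $\oplus$ is bitwise XOR. We store the following.

- The tables $T_{\gamma,e,e'}$, for each $(I,J,\Delta)$. They take at most
$$(n/n_0)^2\cdot K\cdot18h\,|\Omega|^2=18h\,n^2/K$$
words.
- The function $A$, once for each $I$. This suffices because $A$ is determined by $a$. It takes $(n/n_0)K|\Omega|^2=n^{1+o(1)}$ words.
- The function $B$, once for each $(J,\Delta)$. This also takes $n^{1+o(1)}$ words.

The total is $O(n^2/K)=O(n^2/2^{\lambda^{2-\varepsilon}})$.

**Queries.** Given the indices $(I,k,x)$ and $(J,k^*,y)$, put $\Delta=k\oplus k^*$. Evaluate (4) for the instance $(I,J,\Delta)$. This reads at most $18h+2$ words, at addresses determined by the query.

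On the word RAM, the indices are split into triples by integer division. We tabulate the maps
$$(\gamma,k,e,x)\mapsto V_{\gamma,k,e}\,x\qquad\text{and}\qquad(k,T)\mapsto\pi_k^\top T\pi_k\quad(T\in\mathbb F^{r\times r}).$$
These tables do not depend on the input and have size $n^{o(1)}$. A query therefore takes $O(h)=O(1)$ time.

All tables can be filled in polynomial time, by evaluating the definitions of Section 3 one round at a time. ∎

For $D=\log^cn$ we may take $\kappa=1.01$, $\varepsilon=0.7$ and $h=3$, whatever the constant $c$ is. This gives the 56 probes stated in the introduction.

## 5. Arbitrary universes

**Lemma 8.** Suppose that intersection sizes among $N$ subsets of $[D]$ can be computed in time $t$ and space $\Sigma$. Then intersection sizes among at most $N$ arbitrary sets of total size at most $N$ can be computed in time $t+O(1)$ and space $\Sigma+O(N^2/D+1)$.

*Proof.* Rename the elements so that they lie in $[N]$. Draw $\phi:[N]\to[D]$ from a universal hash family of polynomial size. Call $(i,j)$ *bad* if $\phi(u)=\phi(v)$ for some distinct $u\in S_i$ and $v\in S_j$.

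The expected number of bad pairs is at most $\sum_{i,j}|S_i||S_j|/D\le N^2/D$. Fix a function $\phi$ that meets this bound, by exhaustive search.

Store the bad pairs with their answers in a static dictionary, which takes linear space and has constant worst-case lookup time [FKS84]. Every other pair satisfies $|S_i\cap S_j|=|\phi(S_i)\cap\phi(S_j)|$. We answer those pairs with the assumed data structure for the sets $\phi(S_i)$. ∎

**Proof of Theorem 2.** Apply Lemma 8 with $D=\lfloor2^{(\log\log N)^2}\rfloor$, using Theorem 1 with $n=N$ and $\kappa=2$. ∎

## 6. Polylogarithmic query time

With polylogarithmic time we need not merge rounds, and we can replace the $3\times3$ grid of Lemma 4 by a larger one. The construction below is related to matching vector codes with bounded inner products [DGY11].

**Proposition 9.** There is a constant $\varepsilon_0>0$ with the following property. Let $s,D\ge2$ be integers with $s\log s\cdot\log D\le\varepsilon_0\log n$. Then intersection sizes among $n$ subsets of $[D]$ can be computed in time $O(s^2\log D)$ and space $O(n^2\,2^{-s}s^2\log D)$.

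*Proof.* The notation in this proof is independent of Sections 2–4.

**Setup.** Let $q=3s$. By Linnik's theorem, there is a prime $p\equiv1\pmod{qD}$ with $p\le(qD)^{O(1)}$. Then $p>D$, elements of $\mathbb F=\mathbb F_p$ fit in $O(1)$ words, and $\mathbb F$ contains a primitive $q$-th root of unity $\omega$.

Choose $\mathcal K\subseteq[16]^q$ of size $K=2^s$ so that distinct members agree in fewer than $s$ positions. A greedy choice works, because each chosen string excludes at most $\binom qs16^{q-s}\le2^{-s}16^q$ strings.

Let $\Gamma=\mathbb Z_q^{[q]\times[16]}$. For $k\in\mathcal K$, let $\eta_k\in\Gamma$ be the indicator vector of $\{(t,k_t):t\in[q]\}$. A *$k$-line* is a coset $\{x+e\eta_k:e\in\mathbb Z_q\}$.

Put $Z=\{0,\dots,s-1\}$ and $H=\{s,\dots,q-1\}$. For $j\in H$, define a character of $\Gamma$ by
$$\chi_{k,j}(x)=\omega^{\sum_{t=1}^j x_{t,k_t}}.$$
Then
$$\chi_{k,j}(\eta_k)=\omega^j,\qquad \chi_{k',j}(\eta_k)\in\{\omega^\zeta:\zeta\in Z\}\quad\text{for }k'\ne k.\tag{9}$$

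**One round.** Suppose we are given vectors $a(k,X),b(k,X)\in\mathbb F^{4s^2d}$ for every $k\in\mathcal K$ and every $k$-line $X$. Since $|H|=2s$, we can split them into blocks $a_{ij},b_{ij}\in\mathbb F^d$ with $i,j\in H$. Write $a_{ij}(k,x)$ and $b_{ij}(k,x)$ for the blocks belonging to the $k$-line through $x$. Define
$$F(x,y)=\sum_{k'\in\mathcal K}\sum_{i,j\in H}a_{ij}(k',x)\,\chi_{k',i}(x)\,\chi_{k',j}(y),$$
$$G(x,y)=\sum_{k'\in\mathcal K}\sum_{i,j\in H}b_{ij}(k',y)\,\chi_{k',i}(x)^{-1}\chi_{k',j}(y)^{-1},$$
and tabulate $T(x,y)=\langle F(x,y),G(x,y)\rangle$ on $\Gamma^2$.

Fix $k$ and two $k$-lines $X,Y$, with base points $x,y$. For $i,j\in\mathbb Z_q$, put
$$\hat F(i,j)=q^{-2}\sum_{e,e'\in\mathbb Z_q}F(x+e\eta_k,\,y+e'\eta_k)\,\omega^{-ie-je'}.$$
Define $\hat G(i,j)$ in the same way from $G$, with $\omega^{ie+je'}$ in place of $\omega^{-ie-je'}$. By orthogonality of characters,
$$q^{-2}\sum_{X\times Y}T=\sum_{i,j\in\mathbb Z_q}\langle\hat F(i,j),\hat G(i,j)\rangle .$$

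By (9), the terms with $k'=k$ contribute to $\hat F$ and $\hat G$ only on $H\times H$. There they contribute $\theta_{ij}\,a_{ij}(k,X)$ and $\theta_{ij}^{-1}\,b_{ij}(k,Y)$, where $\theta_{ij}=\chi_{k,i}(x)\chi_{k,j}(y)$.

A term of $F$ with $k'\ne k$ depends on $e'$ only through a factor $\omega^{\zeta e'}$ with $\zeta\in Z$. It therefore contributes to $\hat F$ only on $\mathbb Z_q\times Z$. Likewise, a term of $G$ with $k'\ne k$ contributes to $\hat G$ only on $Z\times\mathbb Z_q$.

Hence $\hat F$ vanishes on $Z\times H$ and $\hat G$ vanishes on $H\times Z$. It follows that
$$\langle a(k,X),b(k,Y)\rangle=q^{-2}\sum_{X\times Y}T-\sum_{i,j\in Z}\langle\hat F(i,j),\hat G(i,j)\rangle.\tag{10}$$
The last sum is an inner product of dimension $s^2d$, a quarter of the original dimension. For fixed $(k,X,Y)$, its first vector is determined by $a$ alone and its second by $b$ alone.

**Recursion.** Let $n_0=K|\Gamma|/q=2^{O(s\log s)}$ be the number of pairs $(k,X)$, and let $m=\lceil\log_4D\rceil$. For small enough $\varepsilon_0$ we have $n_0^m\le\sqrt n$. Pad $n$ to a multiple of $n_0^m$, and pad the dimension to $s^24^m$. We solve the more general problem of inner products between two lists of $n$ vectors.

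Split each list into blocks of $n_0$ vectors. As in Section 4, build a table $T$ for every pair of blocks $(I,J)$ and each of the $K$ cyclic shifts of the class labels in block $J$. These tables have
$$(n/n_0)^2K|\Gamma|^2=n^2q^2/K$$
entries in total.

Now fix a position within the row block and a position within the column block. This also fixes the shift. The last sum in (10) then has the form $\langle a'_I,b'_J\rangle$. We thus obtain $n_0^2$ new instances, each with lists of length $n/n_0$ and a quarter of the dimension. A query reads $q^2$ entries of $T$ and continues in one of these instances.

Recurse for $m$ levels. The tables on each level have $n^2q^2/K$ entries in total. After the last level the dimension is $s^2$, and we store all vectors explicitly. This takes $2s^2n\,n_0^m=O(s^2n^{3/2})$ entries, which is within the claimed bound because $2^s\le n_0\le\sqrt n$.

The points on each line are listed in an input-independent table of size $qn_0$. So the query time is $O(mq^2)$. ∎

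**Proof of Theorem 3.** For part 1, apply Proposition 9 with $s=\lfloor\varepsilon_1\log n/(\log\log n)^2\rfloor$, for a small constant $\varepsilon_1>0$ depending on $c$.

For part 2, take $n=N$, $s=\lfloor\varepsilon_1\sqrt{\log N/\log\log N}\rfloor$ for a small absolute constant $\varepsilon_1>0$, and $D=2^s$. Proposition 9 and Lemma 8 give time $O(s^3)$ and space $O(N^2s^3/2^s)$. ∎

## 7. Consequences and an open problem

Write $\Phi(n)=2^{(\log\log n)^{2-\varepsilon}}$, for any fixed $0<\varepsilon<1$.

**Short distances.** Consider an unweighted graph with at most $N$ vertices and edges. Apply Theorem 2 to its closed neighborhoods. This decides whether two vertices are at distance at most 2, in constant time and space $O(N^2/\Phi(N))$. In particular, distinguishing distance 2 from distance at least 4 does not require space $\tilde\Omega(N^2)$. This is the task behind the conditional lower bound for distance oracles of stretch below 2.

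**Other predicates.** Conjecture A cannot be repaired by replacing disjointness with another constant-depth predicate. Let $f(x,y)$ be computed by an $\mathrm{ACC}^0$ circuit of fixed depth and modulus, and of size $s=\log^{O(1)}n$. By Beigel and Tarui [BT94], $f$ is a function of the number of satisfied members of a list of $2^{(\log s)^{O(1)}}$ conjunctions of literals.

Assign to $x$ the set of conjunctions whose $x$-literals it satisfies, and do the same for $y$. The required number is the size of the intersection of these two sets. So for any labels $x_1,\dots,x_n,y_1,\dots,y_n$, Theorem 1 evaluates $f(x_i,y_j)$ in constant time and space $O(n^2/\Phi(n))$.

**Open problem.** Does constant or polylogarithmic query time require space $n^{2-o(1)}$ for a sufficiently large polylogarithmic universe? This weaker hypothesis, used for example in [FQ26], is consistent with our results. So are conditional lower bounds that need only this form.
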